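# Automorphisms and isomorphisms of two-dimensional Artin groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Vaskou computed the automorphism groups of the Artin groups whose defining graph is complete with all labels at least 3. We treat all two-dimensional Artin groups. For a connected graph with at least three vertices, we show that any two Artin generating sets are related by five kinds of explicit moves. We deduce a criterion for the outer automorphism group to be finite, and compute the group in that case. We also prove that every two-dimensional Artin group has finitely generated automorphism group, and we solve the isomorphism problem for these groups.

## 1. Introduction

Let $\Gamma$ be a finite simplicial graph whose edges carry labels $m_{st}\ge2$. The Artin group $A_\Gamma$ is generated by the vertices, with a relation $sts\cdots=tst\cdots$ ($m_{st}$ letters on each side) for each edge. The graph is of *large type* if all labels are at least 3. It is *two-dimensional* if $\frac1p+\frac1q+\frac1r\le1$ for every triangle with labels $p,q,r$. All large-type graphs and all triangle-free graphs are two-dimensional.

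An *Artin generating set* of a group $A$ is the image $S$ of the vertex set under an isomorphism $A_{\Gamma_S}\to A$. The conjugates of its elements are *reflections*. They form a set $R_S$, and we put $R_S^\pm=R_S\cup R_S^{-1}$.

### Previous results

Vaskou [V2] proved that $\mathrm{Out}(A_\Gamma)\cong\mathrm{Aut}(\Gamma)\times\mathbb Z/2$ when $\Gamma$ is complete, of large type, and has at least three vertices. The strongest related results I know are these.

* Huang, Osajda and Vaskou [HOV] extended this to large-type graphs with a "twistless hierarchy terminating in twistless stars".
* Crisp [Cr] described the automorphisms for connected triangle-free graphs of large type.
* When all labels are at least 6, Blufstein, Martin and Vaskou [BMV] decided when Out is finite, and gave generators if $\Gamma$ is connected without cut vertices. Jones [Jo] proved that Out is of type VF for Crisp's class and for connected graphs with labels at least 6. See also [Out] for further work on Out in large type.
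* The isomorphism problem is solved in large type [V1, MV]. Isomorphisms and automorphisms of right-angled Artin groups are known [Dr, Se, La]. Charney and Crisp [CC] showed that $\mathrm{Out}\cong\mathrm{Sym}(3)\times\mathbb Z/2$ for the $(2,4,4)$ triangle. Beyond these classes, isomorphism invariants such as the girth are known [Sa].
* Jones, Mangioni and Sartori [JMS] reduced their *strong twist conjecture*, under a ribbon hypothesis, to graphs without cut vertices, and verified it for several families.

### New results

Write $\mathrm{lk}(s)$ for the set of neighbours of $s$, and $Y^\perp$ for the set of vertices joined to every vertex of $Y$ by an edge labelled 2. A vertex $s$ is *right-angled* if $\mathrm{lk}(s)=s^\perp$. It is *dominated* if moreover $\mathrm{lk}(s)\subseteq\{u\}\cup u^\perp$ for some $u\ne s$. An *even leaf* is a vertex of valence one whose edge has even label.

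A *hinge* is a vertex $J=\{t\}$, or an edge $J=\{s,t\}$ with $m_{st}\ge3$. Put $\Delta_J=t$ or $\Delta_J=sts\cdots$ ($m_{st}$ letters) respectively, and $N_J=J\cup J^\perp$. Each of the following *moves* turns an Artin generating set $S$ into another.

1. **Twist** [BMMN]. For a hinge $J$, conjugate a union of components of $\Gamma_S-N_J$ by a power of $\Delta_J$.
2. **Inversion.** Invert all vertices in one component of the graph obtained by deleting the edges labelled 2.
3. **Transvection.** Replace a right-angled vertex $s$ by $sc$, where $c\in\langle S-s\rangle$ commutes with all of $\mathrm{lk}(s)$.
4. **Leaf inversion** [Cr]. Replace an even leaf $s$, with neighbour $t$ and $m_{st}\ge4$, by $(tst)^{-1}$.
5. **Half twist.** If $\mathrm{lk}(s)=\{t,u\}$ with $m_{st}=m_{tu}=4$ and $m_{su}=2$, replace $s$ by $s^*=(stut)^{-1}$.

Conjugations of $S$ are composites of twists. Moves 2–5 are induced by automorphisms. For move 5, note that $s^*$ commutes with $u$ and that $(ts^*)^2=(sts\,utu)^{-1}$ commutes with $t$. So $s\mapsto s^*$ defines an endomorphism. Its square is the automorphism $s\mapsto\Delta_{tu}^{-1}s\Delta_{tu}$.

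**Theorem A.** *Let $S$ be an Artin generating set of $A$ such that $\Gamma_S$ is two-dimensional, connected, and has at least three vertices. Then every Artin generating set $U$ of $A$ is obtained from $S$ by finitely many moves. If $R_U=R_S$, twists suffice.*

Thus every automorphism is a composite of moves and an isomorphism of labelled graphs. The last assertion is the strong twist conjecture for these groups.

**Corollary B.** *Let $\Gamma$ be as in Theorem A. Then $\mathrm{Out}(A_\Gamma)$ is finite if and only if no vertex is dominated and no $N_J$ separates $\Gamma$. In that case, unless $\Gamma$ is the $(2,4,4)$ triangle,*
$$\mathrm{Aut}(A_\Gamma)\cong A_\Gamma\rtimes\big((\mathbb Z/2)^n\rtimes\mathrm{Aut}(\Gamma)\big),$$
*where $n$ is the number of components left after deleting the edges labelled 2.*

In particular, the conclusion $\mathrm{Out}(A_\Gamma)\cong\mathrm{Aut}(\Gamma)\times\mathbb Z/2$ of [V2] holds, in rank at least three, for every connected large-type graph without separating vertices or edges. It also holds for every two-dimensional complete graph except the $(2,4,4)$ triangle.

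**Corollary C.** *Let $\Gamma$ be any two-dimensional graph. Then $\mathrm{Aut}(A_\Gamma)$ is finitely generated. For any labelled graph $\Gamma'$, we have $A_\Gamma\cong A_{\Gamma'}$ if and only if the two graphs are related by twists, and this is decidable.*

To my knowledge, Theorem A, Corollary B and finite generation were not previously known even for all graphs of large type.

### Method

Section 3 treats the case $R_S^\pm=R_U^\pm$. We fill cycles of standard trees by discs, as in [Cr, V2, BMV, Sa], and orient panels as in [MP1, V2]. The key new step is to minimise an area among the cycles detected by one cohomology class, and to compare fillings in the Deligne complexes of $S$ and $U$. A folding argument in the style of Stallings then produces the twists. Sections 4 and 5 reduce the general case to this one. They build on the analysis of flats in [MP1] and on splittings like those in [JMS].

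## 2. Preliminaries

Until Section 6, defining graphs are two-dimensional and connected, with at least three vertices. We write $A_Y=\langle Y\rangle$, and $C(\cdot)$ for centralisers in $A$. We use the following standard facts.

* $A_Y$ is the Artin group of the induced subgraph on $Y$, and $A_Y\cap A_{Y'}=A_{Y\cap Y'}$ [vdL].
* Two generators are conjugate exactly when a path with odd labels joins them. The conjugacy classes of reflections form a basis of $H_1(A)$.
* By two-dimensionality, each $t^\perp$ is *independent* (spans no edge), and $J^\perp=\emptyset$ for each edge $J$.

### Dihedral groups

Let $P=A_{st}$ have label $m$.

**(D1)** If $m\ge3$, the centre of $P$ is generated by $z_{st}=\Delta_{st}$ ($m$ even) or $z_{st}=\Delta_{st}^2$ ($m$ odd). The central quotient is $\mathbb Z*\mathbb Z/\frac m2$ or $\mathbb Z/2*\mathbb Z/m$ respectively, and $C_P(s)=\langle s,z_{st}\rangle\cong\mathbb Z^2$. Hence $P$ determines $m$, and $P$ is not of the form $\mathbb Z\times$free. Also, if $huh^{-1}=s$ with $h\in P$ and $u\in\{s,t\}$, then $h\in\langle\Delta_{st}\rangle\langle u\rangle$.

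**(D2)** [BMV, §2.4] If $m\ge3$, two distinct reflections of $P$ either generate a nonabelian free group or are simultaneously conjugate to $\{s,t\}$. In particular they do not commute.

**(D3)** [MP1, Lemma 3.1 and Remark 3.2] Suppose $s^{k_1}t^{k_2}\cdots t^{k_{2m}}=1$ with all $k_i\ne0$. Up to cyclic permutation, the exponents are $(k,1,\dots,1,-k,-1,\dots,-1)$ if $m\ge3$, and $(k,l,-k,-l)$ if $m=2$. Here $k_{i+m}=-k_i$, and the cyclic sequence changes sign exactly twice.

### The Deligne complex

The Deligne complex $D_U$ is the realisation of the poset of cosets $\{g\}$, $g\langle u\rangle$ and $gA_J$, where $u\in U$ and $J$ is an edge. These vertices have *types* 0, 1 and 2. Its triangles are Euclidean, with angle $\pi/2$ at type 1 and $\pi/2m_J$ at type 2, and the edge between types 0 and 1 has length 1. This complex is CAT(0) [CD], and every element of $A$ is elliptic or hyperbolic [Br].

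Let $X_U$ be the subgraph spanned by the vertices of types 1 and 2. Points outside $X_U$ have trivial stabiliser. The *chamber* $g$ is the star of $\{g\}$, a cone on the subdivided graph $\Gamma_U$. Its *walls* are the elements of $gUg^{-1}$. The link of $\{g\}$ is $\Gamma_U$ with edge lengths $\pi-\pi/m$.

For (F1) and (F2), see [Cr, Lemma 8] and [MP2, §4].

**(F1)** For a reflection $r$ and $k\ne0$, the *standard tree* $T_r=\mathrm{Fix}(r)=\mathrm{Fix}(r^k)$ is a convex subtree of $X_U$. Each edge of $X_U$ lies in exactly one $T_r$ and has stabiliser $\langle r\rangle$. Any other nontrivial elliptic element fixes a single point, of type 2. Thus a noncyclic subgroup fixes at most one point, a reflection lying in $A_{st}$ is a reflection of $A_{st}$, and $C(z_{st})=A_{st}$ when $m_{st}\ge3$.

**(F2)** For a generator $u$, the group $C(u)=C(u^k)$ is the stabiliser of $T_u$. The quotient $C(u)/\langle u\rangle$ acts cocompactly on $T_u$, with infinite cyclic stabilisers at type 2 vertices and trivial stabilisers elsewhere. So $C(u)=\langle u\rangle\times F$, where $F$ is free of finite rank at least the valence of $u$. If $u$ is right-angled, one can take $F=A_{\mathrm{lk}(u)}$. If $u$ is an even leaf then $C(u)\cong\mathbb Z^2$. Otherwise $C(u)$ contains the free group $F_2$.

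**(F3)** Suppose $g\neq1$ is elliptic, is not a power of a reflection, and $C(g)\supseteq F_2$. Then $C(g)$ is the stabiliser of a type 2 vertex of label at least 3. This follows from (F1) and (D1).

If $\Gamma_S$ satisfies our standing assumptions, so does the graph of any other Artin generating set of $A$. Indeed, two-dimensionality and connectedness are isomorphism invariants [Sa, §1.1]. Moreover $A$ has a nonabelian centraliser of the form $\mathbb Z\times$free, so it is neither cyclic nor dihedral.

### Tiles

A *circuit* is a nontrivial closed edge path with no backtracking, cyclically. If a circuit in a defining graph has labels $m_1,\dots,m_n$, its *area* is
$$\alpha=\sum_{i=1}^n\Big(1-\frac1{m_i}\Big)-2\ \ge0. \tag{1}$$
Area zero occurs only for *flat triangles*, with labels $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$, and for *flat squares*, with labels $(2,2,2,2)$.

Let $M\to D_U$ be a disc diagram with boundary in $X_U$ which is *reduced*, meaning that adjacent triangles have distinct images. We also allow $M$ to be an isometrically embedded plane. A *tile* is the star in $M$ of a type 0 vertex. It maps to a chamber, its boundary reads a circuit of $\Gamma_U$, and its angle at a vertex of label $m$ is $\pi/m$.

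Call $M$ *tight* if it is a surface such that:

* interior vertices of types 1 and 2 have angle $2\pi$;
* boundary vertices have angle $\pi$, except for some type 2 vertices, the *corners*, which have angle $\pi/m$.

The tiles are then polygons with vertices of type 2, glued along whole sides, which we call *panels*. Two tiles sharing a panel lie in chambers $g$ and $gu^k$ with $k>0$. Give the panel *weight* $k$ and a transverse arrow from the first tile to the second. An angle of a tile is *extremal* if the arrows on its two panels both point into the tile or both point out.

**(T1)** The circuits of adjacent tiles share two consecutive edges. So a flat triangle is never adjacent to a flat square.

**(T2)** By (D3), each interior type 2 vertex has exactly two extremal angles. A triangular tile with arrows on all its panels has one or three.

## 3. Generating sets with the same reflections

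**Proposition 3.1.** *If $R_S^\pm=R_U^\pm$, then inversions of $S$ achieve $R_S=R_U$. If $R_S=R_U$, then $S$ and $U$ are related by twists.*

### Type 2 vertices and signs

Let $J=\{s,t\}$ be an edge of $\Gamma_S$. We first show that $A_J$ fixes a point of $D_U$. If $m_J=2$, it is generated by two commuting elliptic elements, so this is clear. Let $m_J\ge3$. If $z_{st}$ were hyperbolic, translation along its axes would give a homomorphism $A_J\to\mathbb R$ killing $s$ and $t$ but not $z_{st}$. So $z_{st}$ is elliptic. It is not a power of a reflection, so its fixed point is unique and is fixed by $A_J$.

Thus $A_J$ lies in the stabiliser $P$ of a type 2 vertex $v_J$ of $D_U$. By symmetry $P$ fixes a point of $D_S$, which must be the unique point fixed by $A_J$. Hence $P=A_J$. We may therefore identify the type 2 vertices of $D_S$ and $D_U$, and labels are preserved.

Choose signs with $s^\epsilon,t^\delta\in R_U$. If $m_J\ge3$, this pair is conjugate to an edge of $\Gamma_U$ by (D2), so it satisfies the braid relation of length $m_J$. By (D3), $\epsilon=\delta$. So inversions achieve $R_S=R_U$.

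Assume from now on that $R_S=R_U$. Every edge of $\Gamma_S$ is then conjugate to an edge of $\Gamma_U$.

### Minimal cycles

Let $\Theta$ be the bipartite graph joining each reflection to the type 2 vertices it fixes. The natural maps $X_S\to\Theta\leftarrow X_U$ are homotopy equivalences, since they replace each standard tree by the cone on its type 2 vertices.

A *polygon* is a circuit in $\Theta$. Its *corners* are its type 2 vertices, and its area is given by (1) using their labels. A circuit in $\Gamma_S$, or the boundary of a tile in either complex, gives a polygon of the same area.

In either Deligne complex, join consecutive corners of a polygon by geodesics in the corresponding standard trees. These *sides* form a closed path without backtracking. A *filling* is a reduced disc diagram for this path. One exists by van Kampen's lemma.

**Lemma 3.2.** *If $M$ fills a polygon $c$, its tiles satisfy $\sum_f\alpha(f)\le\alpha(c)$. In case of equality $M$ is tight, and its corners are those of $c$.*

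*Proof.* A vertex with total angle $\theta$ has curvature $(2-\chi(\text{link}))\pi-\theta$, and the curvatures sum to $2\pi$ [MW, Theorem 4.6].

The centre of a tile $f$ has curvature $-\pi\alpha(f)$. Other interior vertices have curvature at most 0, because links have girth at least $2\pi$. A vertex with disconnected link has curvature at most 0, with equality only if the link consists of two points. No link is a single point.

A link which is an arc maps to a path joining the two directions of the boundary path. Its length is at least $\pi/m$ at a corner of label $m$. Elsewhere it is at least $\pi$, since sides are geodesics. Summing gives the inequality.

In case of equality, all these bounds are attained. If an edge lay in no triangle, some link would contain both an isolated point and an arc, giving negative curvature. Hence all links are connected, and $M$ is a tight disc. ∎

**Lemma 3.3.** *Let $\omega\in H^1(\Gamma_S;\mathbb Z/2)$, and let $c$ have least area among the circuits of $\Gamma_S$ with $\omega(c)\ne0$. Then any filling $M$ of $c$ in $D_U$ is tight, and its type 2 vertices other than corners have label 2.*

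*Proof.* Pull $\omega$ back along $X_S\to X_S/A=\Gamma_S$, and regard it as a class on $\Theta$. A polygon is homologous to the sum of the tile boundaries of any filling. Filling in $D_S$ and using Lemma 3.2 shows that
$$\omega\text{ vanishes on every polygon of area less than }\alpha(c). \tag{2}$$
Some tile $f$ of $M$ has $\omega(f)\ne0$, so $\alpha(f)\ge\alpha(c)$. By Lemma 3.2, equality holds, $M$ is tight, and all other tiles are flat.

Suppose no tile is a flat triangle. A type 2 vertex other than a corner lies in at least two tiles, hence in a flat square. So it has label 2, as required.

Suppose some tile is a flat triangle. If $\alpha(f)>0$, then $f$ is not adjacent to a flat triangle. Otherwise, by (T1), its circuit would contain two edges of that triangle. Replacing them by the third edge, of label $m$, would lower the area by $2/m$, and cancelling backtracks would lower it further. Then (2) would give $\omega(f)=0$. It follows from (T1) and connectedness that all tiles are flat triangles. So $\alpha(c)=0$, and $c$ has $n\in\{3,4\}$ corners.

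For each side of $M$, give all its panels inward arrows or all outward arrows. We claim that each boundary vertex of type 2 other than a corner then has exactly one extremal angle. Let its side lie in $T_r$, and let its tiles lie in chambers $g_1,\dots,g_m$. The cycle of chambers
$$g_1,\dots,g_m,\ r^\epsilon g_m,\dots,r^\epsilon g_1$$
induces the chosen arrows for a suitable $\epsilon=\pm1$. It reads a relation $u^{-\epsilon}wu'^{\epsilon}w^{-1}$ with $2m$ syllables. There is an odd number of sign changes from $u^{-\epsilon}$ to $u'^\epsilon$, and there are two in all by (D3). This proves the claim.

Let $M$ have $i$ interior vertices and $b$ non-corner boundary vertices of type 2. By Euler's formula it has $2i+b+n-2$ tiles. Let $n_0$ count the corners whose two sides are both inward or both outward. Let $\sigma$ count the tiles with three extremal angles. Counting extremal angles by vertices and by tiles gives $2i+b+n_0=(2i+b+n-2)+2\sigma$, so
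$$2\sigma=n_0-n+2 .$$

If $n=4$, alternating the sides gives $\sigma=-1$, which is absurd. If $n=3$, making all sides outward gives $\sigma=1$, and reversing any one side gives $\sigma=0$. So the tile with three extremal angles has a panel on each side. It is therefore all of $M$. ∎

### Heights

Chambers and standard trees now refer to $D_U$. For a reflection or a conjugate of an edge, denoted $J$, let $\mathcal C_J$ be the set of chambers having all elements of $J$ as walls. For each hinge $J$ of $S$ we construct a *height function*
$$h_J:\mathcal C_J\to\mathbb Z,\qquad h_J(\Delta_Jg)=h_J(g)+1 .$$

Let $J=\{s,t\}$ have label at least 3. By (D1), $\mathcal C_J$ is a single $\langle\Delta_J\rangle$-orbit, so $h_J$ exists. Also by (D1), each edge of $T_s\cup T_t$ at $v_J$ lies in exactly one chamber of $\mathcal C_J$.

Let $J=\{t\}$. Then $\mathcal C_t$ is a disjoint union of free $\langle t\rangle$-orbits, one for each type 1 vertex of $T_t$. Suppose $g\in\mathcal C_t$ contains a type 2 vertex $v\in T_t$, and let $r$ be its other wall fixing $v$. The *sheet* of $g$ at $v$ is $\langle r\rangle g$ if $v$ has label 2, and $\mathcal C_{\{t,r\}}$ otherwise.

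The sheets at $v$ are disjoint and are permuted by $t$. Each contains exactly one chamber over each neighbour of $v$ in $T_t$. So they identify the corresponding $\langle t\rangle$-orbits equivariantly. Since $T_t$ is a tree, we can choose $h_t$ to be constant on every sheet.

An *exit* of $J$ is an edge $xy$ of $\Gamma_S$ with $x\in N_J$ and $y\notin N_J$. Its *height* is the value of $h_J$ on the following chambers.

* If $J$ is an edge: the chamber of $\mathcal C_J$ containing the first edge of the geodesic $[v_J,v_{xy}]$.
* If $J=\{t\}$ and $x\in t^\perp$: the chambers containing the first edge of $[v_{tx},v_{xy}]$. They form a sheet.
* If $J=\{t\}$ and $x=t$: the sheet $\mathcal C_{\{t,y\}}$.

**Lemma 3.4.** *Exits leading into the same component of $\Gamma_S-N_J$ have the same height.*

*Proof.* Suppose not. Since $N_J$ is connected, for some $k$ the indicator function of the exits of height $k$ defines a nonzero class $\omega\in H^1(\Gamma_S;\mathbb Z/2)$. Take a circuit of least area on which $\omega\ne0$. It has a subpath $x,y_1,\dots,y_l,x'$ with only its ends in $N_J$ and with exactly one exit of height $k$.

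Erase loops from $y_1,\dots,y_l$, and close up by the geodesic from $x'$ to $x$ in the tree $N_J$. This geodesic is a point, an edge, or two edges labelled 2 with non-adjacent ends. Every edge contributes at least $1/2$ and less than 1 to (1), so the area has not increased.

We obtain an embedded circuit $c$ as in Lemma 3.3. It has exactly two exits, and they have different heights. Let $M$ fill $c$ in $D_U$.

*Case 1: $J$ is an edge of $c$.* The single tile at the corner $v_J$ lies in a chamber of $\mathcal C_J$, and contains the first edges of both sides. So the two heights agree, a contradiction.

*Case 2: $J=\{t\}$ and $t\in c$.* Consecutive tiles along the side in $T_t$ share a panel at a vertex of label 2, so they lie in one sheet. Hence all these tiles have the same height. The first and last of them compute the heights of the two exits, a contradiction.

*Case 3: otherwise.* Now $c\cap N_J=\{x\}$, where either $J$ is an edge, or $J=\{t\}$ and $x\in t^\perp$. Put $v=v_J$ or $v=v_{tx}$ respectively. Since the heights differ, $v$ lies in the interior of the side in $T_x$. By Lemma 3.3 it has label 2, so $J=\{t\}$.

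The interior panel of $M$ at $v$ lies in $T_t$. Continue it straight through interior vertices, all of which have label 2. This path maps without backtracking into the tree $T_t$. So it reaches the boundary at a non-corner vertex whose image is not $v$. That vertex has label 2 and lies on a side in some $T_y$, so $y\in c\cap t^\perp$. Thus $y=x$, contradicting $T_x\cap T_t=\{v\}$. ∎

Each component $B$ of $\Gamma_S-N_J$ therefore has a height $k_B$. To *straighten at $J$* is to replace every $B$ by $\Delta_J^{-k_B}B\Delta_J^{k_B}$. This is a composite of twists.

### End of the proof of Proposition 3.1

For $x\in S$, let $H_x\subseteq T_x$ be the convex hull of the vertices $v_{xy}$ with $y\in\mathrm{lk}(x)$. Let $L$ be the total number of edges in these hulls. Call an edge $J=\{s,t\}$ of $\Gamma_S$ *good* if some $g_J\in\mathcal C_J$ contains all edges of $H_s\cup H_t$ at $v_J$, and *bad* otherwise. Twist $S$ so as to minimise $L$, and then the number of bad edges.

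**Step 1: all edges are good.** Consider the effect of straightening at $J$. The hull of a generator outside $N_J$ is translated. If $J=\{t\}$, then $H_t$ is unchanged, because $t$ fixes $T_t$.

The remaining trees are the $H_x$ with $x\in t^\perp$, rooted at $v_{tx}$, if $J=\{t\}$; or $H_s\cup H_t$, rooted at $v_J$, if $J=\{s,t\}$. Each is a union of branches at its root. The exits ending in one branch have a common height $k$, and that branch is translated by $\Delta_J^{-k}$. The new tree is the union of the translated branches. So $L$ does not increase, and it decreases if two translated branches share their first edge.

Suppose an edge $tx$ of label 2 is bad. Any edge of $T_t$ and any edge of $T_x$ at $v_{tx}$ lie in a common chamber. So one hull, say $H_x$, has two branches at $v_{tx}$. Straightening at $t$ gives them the same first edge and lowers $L$, a contradiction.

Suppose an edge $J$ of label at least 3 is bad. Straightening at $J$ makes it good. As $L$ cannot decrease, the translated branches meet only at $v_J$. So for any other edge $I$, the edges of its two hulls at $v_I$ are translated together with $I$, and $I$ stays good if it was good. This contradicts minimality.

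**Step 2: the only type 2 vertices of $H_s$ are the $v_{sy}$.** For a type 1 vertex $p=g\langle x\rangle$ of $D_S$, put $H(p)=gH_x$. This is well defined since $x$ fixes $H_x$.

If $p\ne p'$ are adjacent in $D_S$ to a type 2 vertex $w$, then $H(p)$ and $H(p')$ share no edge at $w$. To see this, translate so that $w=v_J$. For $x\in J$, let $e_x$ be the edge of $g_J\cap T_x$ at $w$. For $h\in A_J$, the only possible edge of $H(h\langle x\rangle)$ at $w$ is $he_x$, and distinct cosets give distinct edges.

Now let $v\in H_s$ have type 2. Let $\langle s\rangle=p_0,w_1,p_1,\dots,p_{n-1},w_n=v$ be the geodesic in the standard tree of $s$ in $D_S$. Suppose $n\ge2$. By the previous paragraph, the segments $[w_i,w_{i+1}]\subseteq H(p_i)$ concatenate to a geodesic of $T_s$ whose first edge is not in $H_s$. But its ends lie in the convex set $H_s$. So $n=1$, as claimed.

**Step 3: one chamber.** By Steps 1 and 2, each $H_s$ is a point or a star centred at a type 1 vertex. So the chambers $g_I\in\mathcal C_I$, indexed by the edges of $\Gamma_S$, have the following property.

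$(*)$ For each $x\in S$, the chambers $g_I$ with $x\in I$ lie in one $\langle x\rangle$-orbit.

Say that such a family is *constant at $x$* if these chambers coincide. Fix $t\in S$. If $t\in I$, put $k(I)=h_t(g_I)$. Any other edge $I$ meets a unique component $B$ of $\Gamma_S-N_t$, and we put $k(I)=k_B$.

For $x\ne t$, the function $k$ is constant on the edges at $x$. If $x\notin N_t$, this holds because an exit $tx$ has height $h_t(g_{tx})$. If $x\in t^\perp$, then by $(*)$ each geodesic $[v_{tx},v_{xy}]$ lies in $g_{tx}$, so each exit $xy$ has height $h_t(g_{tx})$.

Straighten at $t$, and replace $g_I$ by $t^{-k(I)}g_I$. The graph is unchanged and $(*)$ persists. The family becomes constant at $t$, and remains constant wherever it was. Do this for every vertex. By connectedness, all $g_I$ then equal one chamber $g$, so $S\subseteq gUg^{-1}$. Since $S$ generates $A$, equality holds. ∎

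## 4. Hyperbolic elements with large centralisers

Let $g$ be hyperbolic on $D_U$. The union of its axes splits as $\mathcal T\times\mathbb R$. The group $C(g)$ preserves this splitting and acts by translations on $\mathbb R$ [BH, II.6.8]. Since $D_U$ is two-dimensional, $\mathcal T$ is a real tree. An axis which is a branch point of $\mathcal T$ is a *branch line*.

**(A1)** A branch line consists of edges lying in at least three triangles. So it has no edge between types 0 and 2.

**(A2)** If an axis lies in $T_r$, then $r\in C(g)$, and $\langle r\rangle$ is transitive on the directions of $\mathcal T$ at that point. Indeed, it is transitive on the triangles containing a given edge of $T_r$.

**Lemma 4.1.** *Let $V\subseteq U$ be independent with $|V|\ge2$. Let $g\in A_V$ be a cyclically reduced word involving every letter of $V$. Then $C(g)=C_{A_V}(g)\times A_{V^\perp}$. In particular $C(A_V)=A_{V^\perp}$.*

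*Proof.* Conjugating in $A_V$, write $g=x_1^{k_1}\cdots x_n^{k_n}$ with cyclically consecutive letters distinct. The $g$-invariant path $\ell$ through $\{1\},\langle x_1\rangle,\{x_1^{k_1}\},x_1^{k_1}\langle x_2\rangle,\dots$ is locally geodesic, so it is an axis.

Let $c\in C(g)$. If $c\ell=\ell$, then $\{c\}$ is a vertex of $\ell$, so $c\in A_V$.

Otherwise $\ell$ and $c\ell$ bound a flat strip, which gives a path of length $\pi$ in the link of each vertex of $\ell$. At a type 0 vertex, this path is $x_i,y,x_{i+1}$ with both labels 2. At a type 1 vertex, it passes through a single type 2 vertex. So $y$ does not depend on $i$, and $y\in V^\perp$.

The strip thus starts along the strip $\Sigma$ of width 1 between $\ell$ and a line in $T_y$. The interior of $\Sigma$ contains no branch line and no type 0 vertex. By (A2), the strip crosses $\Sigma$ and then some $y^k\Sigma$ with $k\ne0$. Hence $d(\ell,y^{-k}c\ell)=d(\ell,c\ell)-2$. By induction $c\in A_V\times A_{V^\perp}$. ∎

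**Lemma 4.2.** *Let $g$ be hyperbolic with $C(g)\supseteq F_2$. After conjugating and possibly inverting $g$, one of the following holds.*

1. *$g$ is as in Lemma 4.1, with $|V^\perp|\ge2$.*
2. *$g$ lies in the subgroup generated by a triangle, and its class lies in $2H_1(A)$.*
3. *$g=(babc)^k$ for a triangle with $m_{ab}=m_{bc}=4$ and $m_{ac}=2$. Moreover $C(g)=\langle babc,\,a,\,bcb^{-1}\rangle$, and every reflection in $C(g)$ is conjugate to $a$ or $c$.*

*Proof.* The stabiliser in $C(g)$ of a point of $\mathcal T$ is solvable, since pointwise stabilisers of lines in $D_U$ are cyclic. The stabiliser of a line of $\mathcal T$ is also solvable, since it acts faithfully on a Euclidean plane. So $F_2$ fixes no point of $\mathcal T$, some $h\in C(g)$ is hyperbolic on $\mathcal T$, and $\mathcal T$ is not a line.

Thus $\langle g,h\rangle$ acts as a lattice of translations on a plane $E$ containing a branch line $\ell$. This plane is tight and its tiles are flat. By (T1), it carries either the square tiling or the reflection tiling of one flat triangle of $\Gamma_U$ (see also [MP1, §4]).

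In the square tiling, (A1) shows that $g$ translates a row of squares. The panels crossing this row spell a cyclically reduced word conjugate to $g$. Its letters lie in $y^\perp$, where $y$ is the generator labelling a boundary line of the row. So they form an independent set, and Lemma 4.1 gives case 1.

Assume now that the tiles are triangles. By (A1), $\ell$ is a line of the tiling. By (D3), all panels on a line of the tiling have equal weights and parallel arrows. On the torus $E/\langle g,h\rangle$ there are twice as many tiles as type 2 vertices. So by (T2), every tile has exactly one extremal angle.

*The line $\ell$ lies in a standard tree.* At a vertex of $\ell$ of label $m$, three flat strips along $\ell$ give three galleries of $m$ chambers joining the two edges of $\ell$. Each reads a word of $m-1$ syllables. Any two of these words $w,w'$ give a relation $u^pwu'^qw'^{-1}$ with $2m$ syllables. By (D3), $q=-p$, and the exponent sequence of $w'$ is the reverse of that of $w$. This holds for all three pairs, so $w=w'$. Thus $u^p=wu'^pw^{-1}$, and the two edges lie in the same standard tree.

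*Lines in standard trees.* A line of the tiling lies in a standard tree exactly when, at each of its vertices of label at least 3, the transverse lines have weight 1 and point towards the same end of it. One implication is the braid relation. The other is (D3) applied to $u^2wu'^{-2}w^{-1}$. In particular, by (D3), every line of weight at least 2 lies in a standard tree.

If a line lies in a standard tree, then *all* transverse lines point towards the same end of it. Otherwise the direction would change between the two ends of some panel. One of the two tiles on that panel would then have three extremal angles.

*All lines transverse to $\ell$ have weight 1.* An exception $\ell'$ would cross $\ell$ perpendicularly at a vertex of label 2, and would lie in a standard tree. Take $\ell$ and $\ell'$ as coordinate axes, oriented so that transverse lines point towards their positive ends. The tiling contains a line of positive slope. It separates these two ends, a contradiction.

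Reading along $\ell$, we find that $g^{\pm1}$ is conjugate to a power of the positive word describing one period of that line. Up to symmetry these words are as follows; they also appear in [MP1, Theorem B].

| $(m_{ab},m_{bc},m_{ac})$ | periods |
|---|---|
| $(3,3,3)$ | $(abc)^2$ |
| $(3,6,2)$ | $bcbcb\cdot a$ and $ba\cdot cbcbc\cdot ab\cdot c$ |
| $(4,4,2)$ | $aba\cdot cbc$ and $bab\cdot c$ |

All except the last have class in $2H_1(A)$, which is case 2.

Finally, let $g=e^k$ with $e=babc$. The tiles in the chambers $1,b,ba,bab$ and their $\langle e\rangle$-translates form a strip $\Sigma$. It is bounded by axes in $T_a$ and $T_{bcb^{-1}}$, and has no branch line in its interior. By (A2), $\mathcal T\times\mathbb R$ is the union of the $\langle a,bcb^{-1}\rangle$-translates of $\Sigma$, and $C(g)$ permutes these strips. An element of $C(g)$ preserving $\Sigma$ translates it by whole periods, so it lies in $\langle e\rangle$. This computes $C(g)$.

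A reflection in $C(g)$ fixes an axis pointwise. That axis lies in $X_U$, so it bounds a translate of $\Sigma$. This gives case 3. ∎

## 5. Proof of Theorem A

Let $S$ and $U$ be arbitrary Artin generating sets of $A$. We show that moves can reduce the number of elements of $S$ outside $R_U^\pm$.

**Lemma 5.1.** *Suppose $s\in S-R_U^\pm$ is not an even leaf. Then one of the following holds.*

* *(a) $s$ is right-angled. The subgroup $A_{\mathrm{lk}(s)}$ is conjugate to $A_{Y'}$ for some $Y'\subseteq U$, and has nonabelian centraliser.*
* *(b) $s$ is conjugate into the subgroup generated by a triangle of $\Gamma_U$. It admits a half twist, which takes it into $R_U^\pm$.*

*Proof.* The element $s$ is primitive in $H_1(A)$, and $C(s)\cong\mathbb Z\times F$ with $F$ nonabelian free. By (F3) and (D1), $s$ is hyperbolic on $D_U$. By primitivity, it is in case 1 of Lemma 4.2, or in case 3 with $k=\pm1$. Conjugate $U$ accordingly.

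*Case 1.* Put $Y'=V^\perp\subseteq U$. Then $C(s)=\langle s\rangle\times A_{Y'}$, and $A_{Y'}$ commutes with the nonabelian group $A_V$. Let $t\in\mathrm{lk}(s)$. Put $z=t$ if $m_{st}=2$, and $z=z_{st}$ otherwise. Some $y=zs^j$ lies in $A_{Y'}$.

Suppose $y$ fixes only one point of $D_S$. Then $A_V\subseteq A_{st}$. Since $A_V$ is noncyclic, its centraliser fixes the same point, so $A_{Y'}\subseteq A_{st}$. This is impossible, because the centraliser of $s$ in $A_{st}$ is abelian.

So $y$ is a power of a reflection $r\ne s$ of $A_{st}$, and $r$ commutes with $s$ by (F2). By (D2), $m_{st}=2$, and hence $y=t$. Thus $s$ is right-angled and $\mathrm{lk}(s)\subseteq A_{Y'}$. Comparing with $C(s)=\langle s\rangle\times A_{\mathrm{lk}(s)}$ gives $A_{\mathrm{lk}(s)}=A_{Y'}$, which is (a).

*Case 3.* Here $s^{\pm1}=babc$, and $C(s)/\langle s\rangle$ is generated by two elements. Consider the homomorphism $A\to\mathbb Z/2$ sending all of $S$ to 1. It kills one of $a$ and $bcb^{-1}$; call this element $f$. Then $f\notin R_S^\pm$, and $f$ is conjugate to a vertex of $\Gamma_U$ that is neither a leaf nor right-angled.

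Apply the preceding arguments with $S$ and $U$ exchanged. They show that $f$ is in case 3 on $D_S$. So $f^{\pm1}$ is conjugate to $ts'tu$, for a triangle of $\Gamma_S$ with $m_{s't}=m_{tu}=4$ and $m_{s'u}=2$.

As $s$ commutes with $f$, it is conjugate to $s'$ or $u$. Since $ts'tu$ is conjugate to $tuts'$, we may assume it is conjugate to $s'$. By (F2), $s'$ has valence two. Its labels are even, so it is conjugate to no other generator, and $s=s'$. The half twist replaces $s$ by $(stut)^{-1}$, a conjugate of $f^{\mp1}$. This is (b). ∎

The neighbour $t$ of an even leaf $s$ always lies in $R_U^\pm$. Indeed, $t$ is not a leaf, it admits no half twist, and $C(A_{\mathrm{lk}(t)})\subseteq C(s)$ is abelian.

**Lemma 5.2.** *Let $s\in S$ be an even leaf with neighbour $t$ and label $m\ge4$. Then $s$ or $(tst)^{-1}$ lies in $R_U^\pm$.*

*Proof.* The element $z=z_{st}$ has centraliser $A_{st}$, which contains $F_2$ and is not $\mathbb Z\times$free. So $z$ is not a power of an element of $R_U$, and it is not in case 1 of Lemma 4.2.

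Suppose $z$ is hyperbolic on $D_U$. It is then conjugate into the subgroup of a triangle of $\Gamma_U$. Let $\chi:A\to\mathbb Z$ send $s$ to 1 and $S-s$ to 0. Since $\chi(z)\neq0$, some vertex $a$ of that triangle has $\chi(a)\ne0$.

If $a\in R_S^\pm$, then $a$ is conjugate to $s^{\pm1}$. This is impossible, as $C(s)$ is abelian and $C(a)$ is not. Otherwise, since a vertex of a triangle is not right-angled, Lemma 5.1 conjugates $a$ into the subgroup of a triangle of $\Gamma_S$. But $\chi$ vanishes there, a contradiction.

By (F3), $A_{st}$ is therefore the stabiliser of a type 2 vertex of $D_U$. Since $t\in R_U^\pm$, there is an automorphism $\psi$ of $A_{st}$ with $\psi(t)=t$ and $\psi(s)\in R_U^\pm$.

Put $x=st$, so that $z=x^{m/2}$ and $A_{st}/\langle z\rangle=\langle\bar x\rangle*\langle\bar t\rangle$. The image of $\psi(x)$ has finite order and generates this free product together with $\bar t$. By normal forms, $\psi(x)=t^kx^jt^{-k}$ for some integers $j,k$. Since $\psi(z)=z^{\pm1}$, we have $j=\pm1$. So $\psi(s)$ is conjugate to $xt^{-1}=s$ or to $x^{-1}t^{-1}=(tst)^{-1}$. ∎

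We next use the Fouxe-Rabinovitch generators for automorphisms of a free product (see [Gi]) in the following form.

**(FR)** Let $G=G_1*\dots*G_n*F(\Lambda)$ with all $G_i\neq1$. The automorphisms that restrict to a conjugation on each $G_i$ are generated by:

* conjugations of one $G_i$ by an element of some $G_j$ or of $\Lambda$;
* inversions of one $\lambda\in\Lambda$;
* maps $\lambda\mapsto\lambda c$, with $c$ in some $G_j$ or in $\Lambda-\lambda$.

This is usually stated for noncyclic, freely indecomposable $G_i$. The general case follows by extending the automorphism to the free product with factors $G_i\times\mathbb Z$, and afterwards killing the added copies of $\mathbb Z$.

**Lemma 5.3.** *Let $s\in S$ be right-angled with link $Y$. Suppose $A_Y$ is conjugate to $A_{Y'}$ for some $Y'\subseteq U$. Then a sequence of moves takes $s$ into $R_U^\pm$ and keeps every generator that was in $R_U^\pm$ there.*

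*Proof.* We may twist and conjugate $U$, since this preserves $R_U$. So assume $A_Y=A_{Y'}$. Both sets are independent, and they have the same size.

*Normalisation when $Y=\{t\}$.* We arrange that no generator other than $t$ is both conjugate to $t$ and a cut vertex. Suppose $t'$ is one, and take a component of $\Gamma_S-t'$ not containing $t$. Twist it successively along the edges of a shortest odd-labelled path from $t'$ to $t$. This reattaches it at $t$ and increases the valence of $t$, so the process terminates. Normalise $U$ in the same way. Note that $C(t)\supseteq F_2$.

*Two splittings.* Let $\Lambda\ni s$ be the set of right-angled vertices with link $Y$. Call the components of $\Gamma_S-(Y\cup\Lambda)$ *pieces*. Then $A$ splits as a graph of groups with all edge groups $A_Y$. There is a central vertex $A_Y$, an adjacent vertex $A_{B\cup Y}$ for each piece $B$, and a loop for each element of $\Lambda$.

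Put $Z=C(A_Y)$ and $Z_B=Z\cap A_{B\cup Y}$. Let $G$ and $G_B$ be their quotients by $Z\cap A_Y$. Using primes for $U$, we have
$$G=(\ast_B\,G_B)*F(\Lambda)=(\ast_{B'}\,G_{B'})*F(\Lambda'). \tag{3}$$
If $|Y|\ge2$, this follows from Lemma 4.1, which gives $Z=A_{Y^\perp}$ and $Z_B=A_{B\cap Y^\perp}$. If $Y=\{t\}$, it follows from the action of $Z$ on $\mathrm{Fix}(t)$ in each Bass–Serre tree, because $g^{-1}tg\in\langle t\rangle$ implies $g\in Z$.

Let $\mathcal B$ be the Bass–Serre tree of the splitting of $A$ coming from $U$. It contains the tree $\mathcal B_0$ of the second decomposition in (3), as the $Z$-orbit of the star of the central vertex. All edges of $\mathcal B_0$ have stabiliser $A_Y$.

*Claim: each $Z_B$ fixes a point of $\mathcal B_0$.*

First let $|Y|\ge2$. A piece with one vertex misses $Y^\perp$, so assume $|B|\ge2$. For each vertex or edge $I$ of $B$, let $\mathcal B_I$ be the fixed subtree of $A_I$, or its minimal invariant subtree if it has no fixed point. Since $A_I\cap A_Y=1$, edges of $\mathcal B_0$ have trivial stabiliser in $A_I$.

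If $I$ is an edge, $A_I$ has no nontrivial splitting over the trivial group, so $\mathcal B_I$ contains no edge of $\mathcal B_0$. For $b\in I$, the same holds for $\mathcal B_b$, which is a fixed subtree or an axis in $\mathcal B_I$. Moreover $\mathcal B_b$ meets $\mathcal B_I$. The union of all these subtrees is connected, so it projects to a single point of $\mathcal B_0$. Each $b\in B\cap Y^\perp$ preserves both $\mathcal B_b$ and $\mathcal B_0$, and therefore fixes that point.

Now let $Y=\{t\}$. Edge stabilisers are cyclic, so any element whose centraliser contains $F_2$ is elliptic on $\mathcal B$. For each edge $I$ of $B\cup\{t\}$, the group $A_I$ fixes a vertex:

* If $m_I\ge3$, the generator of its centre is elliptic and fixes no edge.
* If $m_I=2$ and neither end is a leaf, the ends are commuting elliptic elements.
* If $m_I=2$ and one end is a leaf, that leaf is neither $t$ nor in $\Lambda$. So the other end is a cut vertex different from $t$. It is elliptic, and by the normalisation it fixes no edge.

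Each such fixed vertex is unique, since $A_I$ is noncyclic. Suppose an edge $\varepsilon$ of $\mathcal B$ separates two of them. This partitions the edges of $B\cup\{t\}$ into two nonempty classes. A generator incident to both classes fixes $\varepsilon$. So there is exactly one such generator, it is conjugate to $t$, and it is a cut vertex of $B\cup\{t\}$. It is not $t$, because $B$ is connected. It is then a cut vertex of $\Gamma_S$, contradicting the normalisation.

Hence $A_{B\cup Y}$ fixes a vertex, and $Z_B$ fixes its projection to $\mathcal B_0$. The claim is proved.

*Conclusion.* Each nontrivial $G_B$ is conjugate in $G$ into some $G_{B'}$, and conversely by symmetry. Distinct conjugates of factors in a free product meet trivially. So the nontrivial $G_B$ and $G_{B'}$ match bijectively up to conjugacy. Killing them shows $|\Lambda|=|\Lambda'|$. Thus some automorphism $\theta$ of $G$ restricts to a conjugation on each $G_B$ and sends $\Lambda$ to $\Lambda'$.

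Each generator in (FR) lifts to an automorphism of $A$ fixing $Y$. Those of the first kind lift to conjugations of a piece. These preserve $R_S$, so by Proposition 3.1 they change $S$ by twists. The others lift to inversions and transvections.

Automorphisms carry moves to moves. So $\theta$ lifts to an automorphism that changes $S$ by moves. It sends each generator outside $\Lambda$ to a conjugate, and sends $\Lambda$ to $\Lambda'$ modulo $Z\cap A_Y$. This last group is trivial or $\langle t\rangle$, and transvections by powers of $t$ remove the discrepancy. ∎

**Proof of Theorem A.** Let $s\in S-R_U^\pm$. If $s$ is not an even leaf, apply Lemma 5.1, followed in case (a) by Lemma 5.3. If $s$ is an even leaf, its neighbour lies in $R_U^\pm$. Apply Lemma 5.3 if the label is 2, and Lemma 5.2 otherwise. In every case the number of generators outside $R_U^\pm$ decreases.

Eventually $S\subseteq R_U^\pm$. Since $S$ generates $H_1(A)$, it meets every conjugacy class of $R_U$ up to inversion. So $R_S^\pm=R_U^\pm$, and Proposition 3.1 completes the proof. ∎

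## 6. Proofs of the corollaries

**Proof of Corollary B.** Let $S$ be the vertex set. If $s$ is dominated by $u$, the transvection $s\mapsto su$ has infinite order on $H_1$.

Suppose $N_J$ separates. Conjugating one component of $\Gamma-N_J$ by $\Delta_J^2$ defines an automorphism $\tau$. Measure heights in $D_S$. The generating set $\tau^k(S)$ has exits at $J$ whose heights differ by $2k$. For a generating set $gSg^{-1}\supseteq J$, all exits have height $h_J(g)$. So $\tau^k$ is not inner for $k\ne0$.

Conversely, suppose no vertex is dominated and no $N_J$ separates. The $(2,4,4)$ triangle has finite Out by [CC], so exclude it.

* There is no leaf. A leaf of label 2 is dominated. Any other leaf, with neighbour $t$, is a component of $\Gamma-N_t$, hence the only one. A third vertex would then be a leaf of label 2 at $t$.
* There is no half twist, since the edge $\{t,u\}$ would separate.
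* There is no nontrivial transvection. For right-angled $s$, Lemma 4.1 gives $C(A_{\mathrm{lk}(s)})=A_{\mathrm{lk}(s)^\perp}=\langle s\rangle$.
* Every twist replaces $S$ by a conjugate.

By Theorem A, every automorphism is a product of an inner automorphism, inversions and a graph automorphism. The last two kinds generate $(\mathbb Z/2)^n\rtimes\mathrm{Aut}(\Gamma)$.

Suppose conjugation by $g$ lies in this finite group. Then $g$ permutes the vertices $A_J$ of $D_S$, where $J$ runs over the edges. These lie in distinct orbits, so $g\in\bigcap_JA_J$. This intersection is trivial because $\Gamma$ has no leaf. Hence the centre is trivial and the product is semidirect. ∎

**Proof of Corollary C.** First let $\Gamma$ be as in Theorem A. Only twists can change the labelled graph, which gives the isomorphism criterion. Twists preserve the number of vertices and the set of labels. So the twist class of $\Gamma$ is finite and can be listed.

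Consequently $\mathrm{Aut}(A_\Gamma)$ acts on the Artin generating sets with finitely many orbits and finite stabilisers. For each orbit representative $S$, all moves are composites of finitely many moves and their translates. For transvections at $s$, this holds because the centraliser of $\mathrm{lk}(s)$ in $A_{S-s}$ is a retract of $C(A_{\mathrm{lk}(s)})$, which is finitely generated by (F2) or Lemma 4.1.

Join generating sets by these finitely many moves and their translates. By Theorem A the resulting graph is connected. The action on it is cocompact with finite stabilisers, so $\mathrm{Aut}(A_\Gamma)$ is finitely generated.

For a single vertex or edge, the assertions follow from (D1) and [GHMR], the abelian cases being classical. In general, the components of $\Gamma$ give the Grushko decomposition of $A_\Gamma$. Its uniqueness reduces the isomorphism criterion to the components. Finally, a free product of finitely many finitely generated, freely indecomposable groups has finitely generated automorphism group whenever each factor does [Gi]. ∎
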